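\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb}

\keywords{Approximately convex sets, Brunn-Minkowski inequality, Freiman's $3k-4$ theorem, Hyers-Ulam stability, best constants}
\subjclass{Primary: 52A40, 11P70; Secondary: 26B25, 41A44, 14M25}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{remarks}{Remarks}

\DeclareMathOperator{\Co}{Co}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}

\begin{document}
\numberwithin{equation}{section}

\title[Approximately Convex Sets and Freiman's Theorem]
{Approximately Convex Sets and the Best Constants in a Theorem of Freiman Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge2$ and let $A\subseteq\R^n$ be a compact set of positive measure. We prove that
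$$
|A+A|\ge(2^n-1)|A|+\min\{|\Co(A)|,\,2|A|\}.
$$
This extends Freiman's $3k-4$ theorem from the line to every dimension. It shows that if the set of midpoints of $A$ has measure $(1+\delta)|A|$ with $\delta<2^{-n}$, then $|\Co(A)\setminus A|\le 2^n\delta|A|$. The range of $\delta$ is optimal, and $2^n$ is the best constant on that range. We also obtain explicit estimates, again in the optimal range, for sums of two different sets and for repeated sums. The proofs rest on an algebraic construction in positive characteristic which replaces $A$ by a subset of a simplex.
\end{abstract}

\maketitle

\section{Introduction}

We begin with notation. Throughout, $n\ge2$. The Lebesgue measure of $A\subseteq\R^n$ is $|A|$, its convex hull is $\Co(A)$, and $A+B=\{x+y: x\in A,\ y\in B\}$. We realize the standard simplex as
$$
\Delta_n=\Big\{x\in\R^n: x_i\ge0,\ \sum_{i=1}^n x_i\le1\Big\},
$$
with vertices $e_0=0,e_1,\dots,e_n$. We put $\mu(A)=n!\,|A|$, so that $\mu(\Delta_n)=1$. Points of $\R^n$ are written $x=(x',x_n)$, the $\ell_1$ norm is $\|\cdot\|$, and $s_+=\max\{s,0\}$. Let us call a compact set $A$ of positive measure \emph{$\delta$-convex in measure} if
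$$
\big|\tfrac12(A+A)\big|\le(1+\delta)|A|.
$$

Hyers and Ulam \cite{HU} proved that an approximately convex function is close to a convex one. Dilworth, Howard and Roberts found the best constants for this theorem in every dimension \cite{DHR}, and studied the corresponding estimate for the convex hull of a set \cite{DHR1}. In those papers the errors are measured uniformly. When they are measured by volume, one arrives at the stability problem for the Brunn-Minkowski inequality. On the line the best constants are given by the continuous form of Freiman's $3k-4$ theorem \cite{F,Ru}, which is the case $n=1$ of
\begin{equation}\label{eq:main}
|A+A|\ge(2^n-1)|A|+\min\{|\Co(A)|,\,2|A|\}.
\end{equation}
Our main result is that \eqref{eq:main} holds for all $n$.

In Section~2 we show that, for this problem, the simplex is an extremal convex hull. To any finite union $A$ of lattice cubes we attach a subset of $\Delta_n$ with three features: (i) its density in $\Delta_n$ equals the density of $A$ in $\Co(A)$; (ii) it is closed under transferring mass out of the last coordinate; (iii) its sums with itself and with the vertices of $\Delta_n$ give a lower bound for $|A+A|$. A triangulation of $\Co(A)$ does not achieve this, since the density varies from one simplex to the next. We use instead a generic system of Laurent polynomials over a field of characteristic $p$, and let $p\to\infty$.

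In Section~3 we prove \eqref{eq:main}. It follows that a set which is $\delta$-convex in measure with $\delta<2^{-n}$ satisfies $|\Co(A)\setminus A|\le2^n\delta|A|$, and in particular fills more than half of its convex hull. Previously, a linear estimate was known for sufficiently small $\delta$ with a constant of size $(4n)^{5n}$ \cite{HST}, and $2^{-n}$ was known to be the threshold below which $|\Co(A)|/|A|$ is bounded \cite{HK}. We also prove inequalities for two sets and for repeated sums. No earlier stability theorem in $\R^n$ is used.

An account of the stability problem may be found in the introduction to \cite{FHT}. The closest results are compared with ours in the remarks at the end.

\section{Reduction to the Simplex}

We use the Brunn-Minkowski inequality for nonempty $\sigma$-compact sets, and the following three results.

\smallskip
(A) (Bernstein and Kouchnirenko \cite{Be,Ko}; for arbitrary characteristic see \cite{Mo}.) Let $Q\subseteq\R^n$ be a lattice polytope and $M$ a positive integer. Let $g_1,\dots,g_n$ be Laurent polynomials in $n$ variables over an algebraically closed field. Suppose that the exponents of $g_1,\dots,g_{n-1}$ lie in $Q$ and those of $g_n$ lie in a lattice translate of $MQ$. Then there are at most $Mn!\,|Q|$ isolated common zeros with nonzero coordinates, counted with multiplicity. Equality holds if $M=1$, each $g_i$ has Newton polytope $Q$, and the nonzero coefficients are algebraically independent over the prime field.

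(B) (Hou, Leung and Xiang \cite{HLX}.) Let $E/K$ be a separable field extension of degree $D$ with no proper intermediate field. If $L,L'$ are nonzero $K$-subspaces of $E$, then the span of their products has dimension at least $\min\{D,\dim L+\dim L'-1\}$.

(C) (Macbeath \cite{Ma}.) If $U,U'$ are nonempty $\sigma$-compact subsets of a torus with Haar probability measure $\nu$, then $\nu(U+U')\ge\min\{1,\nu(U)+\nu(U')\}$.
\smallskip

A subset $S$ of a nonnegative orthant is a \emph{down-set} if $x\in S$ and $0\le y\le x$ (coordinatewise) imply $y\in S$. We say that $S\subseteq\R^n_+$ is \emph{shifted} if
$$
(x',s)\in S,\quad 0\le h\le s,\quad y\in h\Delta_{n-1}\qquad\Longrightarrow\qquad(x'+y,s-h)\in S.
$$
Dilates of shifted sets are shifted. So are sums, since $h$ and $y$ may be divided proportionally between the summands.

\begin{lemma}\label{lem:top}
If $S$ is bounded, $\sigma$-compact and shifted, then
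$$
\mu(S\cap\{x_n\ge1\})\le\big(\mu(S)^{1/n}-1\big)_+^n.
$$
\end{lemma}

\begin{proof}
Let $Y=(S\cap\{x_n\ge1\})-e_n$. If $y\in Y$ and $w\in\Delta_n$, then $w'\in(1-w_n)\Delta_{n-1}$. Applying the definition to $y+e_n$ with $h=1-w_n$ gives $y+w\in S$. Thus $Y+\Delta_n\subseteq S$, and if $Y$ is nonempty then $\mu(Y)^{1/n}+1\le\mu(S)^{1/n}$.
\end{proof}

A \emph{lattice set} is a nonempty finite union of cubes $z+[0,1]^n$ with $z\in\Z^n$. A sum of lattice sets is a lattice set. For the rest of this section fix a lattice set $A\supseteq[0,1]^n$ and put $P=\Co(A)$.

Let $p$ be a prime and put $D=n!\,p^n|P|$. Let $K$ be the field of rational functions over $\F_p$ in indeterminates $\xi_{i,z}$, where $0\le i\le n$ and $z\in pA\cap\Z^n$. In $R=K[t_1^{\pm1},\dots,t_n^{\pm1}]$ define
$$
g_i=\sum_{z\in pA\cap\Z^n}\xi_{i,z}\,t^z\qquad(0\le i\le n),
$$
and let $E=R/(g_1,\dots,g_n)$. Each $g_i$ has Newton polytope $pP$, and $e_0,\dots,e_n$ are among its exponents.

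\begin{lemma}\label{lem:field}
$E$ is a separable field extension of $K$ of degree $D$ with no proper intermediate field. The image of $g_0$ in $E$ is nonzero.
\end{lemma}

\begin{proof}
For $i\ge1$ the equation $g_i=0$ expresses $\xi_{i,0}$ in terms of the other variables. So $\F_p[\xi][t^{\pm1}]/(g_1,\dots,g_n)$ is the ring of polynomials in the remaining $\xi$'s and in $t^{\pm1}$. This ring is a domain, and $E$ is a localization of it. By (A) the system $g_1=\dots=g_n=0$ has isolated zeros, of total multiplicity $D$. Hence $E$ is a field of degree $D$ over $K$. Both $g_0$ and $\det(\partial g_i/\partial t_j)_{i,j\ge1}$ are nonzero polynomials which do not involve the eliminated variables, so they are nonzero in $E$. In particular $E/K$ is separable.

It follows that $E\otimes_KE$ is a product of fields. Write $t$ and $\tilde t$ for the two copies of the variables. There is exactly one factor in which $t=\tilde t$. If we invert $t_j-\tilde t_j$, then the equations $g_i(t)=g_i(\tilde t)=0$ can be solved for $\xi_{i,0}$ and $\xi_{i,e_j}$. As before, the result is either zero or a domain, and in the latter case $t_l\ne\tilde t_l$ there for every $l$. Thus $E\otimes_KE$ has at most one further factor. A proper intermediate field $F$ would give surjections $E\otimes_KE\to E\otimes_FE\to E$, neither of them injective. This is impossible for a product of at most two fields.
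\end{proof}

Put $u_i=g_i/g_0$ for $0\le i\le n$, so that $u_0=1$. By Lemma~\ref{lem:field} and Hensel's lemma, the completion of $R$ at the maximal ideal $(g_1,\dots,g_n)$ is $E[[u_1,\dots,u_n]]$, where the copy of $E$ contains $K$. We regard $R$ as a subring of it.

Order $\Z_+^n$ by $\|\alpha\|$, and break ties by comparing $\alpha_n$, then $\alpha_{n-1}$, and so on. This is a well-ordering compatible with addition, and $\alpha-e_i+e_j$ precedes $\alpha$ when $0\le j<i$. The \emph{leading term} of a nonzero power series is its term with least exponent. For a lattice set $X$ let
$$
V_X=\operatorname{span}_K\{t^z: z\in p^2X\cap\Z^n\}.
$$
Let $L_X(\alpha)$ be the $K$-subspace of $E$ consisting of $0$ and those $y$ for which $yu^\alpha$ is the leading term of an element of $V_X$. Put $d_X(\alpha)=\dim_KL_X(\alpha)$, so that $0\le d_X(\alpha)\le D$.

\begin{proposition}\label{prop:d}
Let $X$ and $Y$ be lattice sets.
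\begin{enumerate}
\item[(a)] $\sum_\alpha d_X(\alpha)=\#(p^2X\cap\Z^n)$.
\item[(b)] If $d_X(\alpha)$ and $d_Y(\beta)$ are positive, then
$$d_{X+Y}(\alpha+\beta)\ge\min\{D,\,d_X(\alpha)+d_Y(\beta)-1\}.$$
\item[(c)] $d_{A+X}(\alpha+pe_i)\ge d_X(\alpha)$ for $0\le i\le n$.
\item[(d)] If $0\le j<i\le n$ and $p\nmid\alpha_i$, then $d_X(\alpha-e_i+e_j)\ge d_X(\alpha)$.
\item[(e)] If $M$ is a positive integer and $X$ lies in a lattice translate of $MP$, then $d_X(\alpha)=0$ whenever $\|\alpha\|>Mp$.
\end{enumerate}
\end{proposition}

\begin{proof}
The spaces $L_X(\alpha)$ are the successive quotients of a filtration of $V_X$, which gives (a). Since $V_XV_Y\subseteq V_{X+Y}$ and leading terms multiply, we have $L_X(\alpha)L_Y(\beta)\subseteq L_{X+Y}(\alpha+\beta)$. So (b) follows from (B) and Lemma~\ref{lem:field}.

Because the characteristic is $p$,
$$
g_0^pu_i^p=g_i^p=\sum_z\xi_{i,z}^p\,t^{pz}\in V_A.
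$$
The series $g_0$ has a nonzero constant term. Hence $d_A(pe_i)\ge1$, and (c) follows from (b).

For (d), let $\partial$ be the derivation of $R$ which sends $\xi_{i,z}$ to $\xi_{j,z}$ for each $z$, and which kills $t$ and the other $\xi$'s. It maps $K$ into $K$ and $V_X$ into $V_X$, and it extends by continuity to $E[[u]]$. Differentiating the minimal polynomial of an element of $E$, which is separable, shows that $\partial E\subseteq E$. Also $\partial u_i=u_j$, and $\partial u_l=0$ for $l\ne i$. Therefore
$$
\partial\Big(\sum_\beta y_\beta u^\beta\Big)=\sum_\beta(\partial y_\beta)u^\beta+\sum_\beta\beta_iy_\beta u^{\beta-e_i+e_j}.
$$
If $v$ has leading term $yu^\alpha$ and $p\nmid\alpha_i$, then $\partial v$ has leading term $\alpha_iyu^{\alpha-e_i+e_j}$. Thus $L_X(\alpha)\subseteq L_X(\alpha-e_i+e_j)$.

For (e), let $v\in V_X$ have leading exponent $\alpha$, and let $G$ be its homogeneous part of degree $\|\alpha\|$. Since $K$ is infinite, there is $\lambda\in K^n$ with $\lambda_n=1$ and $G(\lambda)\ne0$. The quotient of $E[[u]]$ by $v$ and the elements $g_i-\lambda_ig_n$ $(1\le i<n)$ is $E[[u_n]]/(u_n^{\|\alpha\|})$, which has dimension $D\|\alpha\|$ over $K$. So these $n$ Laurent polynomials have isolated common zeros of total multiplicity at least $D\|\alpha\|$. The exponents of $v$ lie in a lattice translate of $Mp\,(pP)$. By (A), $D\|\alpha\|\le MpD$.
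\end{proof}

We now let $p\to\infty$.

\begin{theorem}\label{th:model}
To every lattice set $X$ one can assign bounded $\sigma$-compact shifted sets $X_0,X_1,\ldots\subseteq\R_+^{n-1}\times[0,1)$, all but finitely many of them empty, so that the following hold for all lattice sets $X,Y$ and all $k,l\ge0$.
\begin{enumerate}
\item[(i)] $\sum_k\mu(X_k)=|X|/|P|$.
\item[(ii)] $(X_k+Y_l)\cap\{x_n<1\}\subseteq(X+Y)_{k+l}$.
\item[(iii)] $e_i+X_k\subseteq(A+X)_k$ for $0\le i<n$, and $X_k\subseteq(A+X)_{k+1}$.
\item[(iv)] $A_0$ is a down-set contained in $\Delta_n$, and $A_k$ is empty for $k\ge1$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $\beta\in\Z_+^{n-1}$ and $k\ge0$ put
$$
N_{X,k}(\beta)=\frac1{pD}\sum_{j=0}^{p-1}d_X(\beta,kp+j)\in[0,1].
$$
By Proposition~\ref{prop:d}(d), the terms of this sum are nonincreasing in $j$, and for $1\le i<n$ we have
\begin{gather}
N_{X,k}(\beta+e_i)\ge N_{X,k}(\beta)-1/p,\label{eq:N1}\\
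N_{X,k}(\beta+e_i)\le N_{X,k}(\beta)\qquad\text{if }p\nmid\beta_i+1.\label{eq:N2}
\end{gather}
Indeed, \eqref{eq:N1} comes from $d_X(\beta+e_i,kp+j-1)\ge d_X(\beta,kp+j)$ for $1\le j<p$.

We claim that, if $N_{X,k}(\beta)$ and $N_{Y,l}(\gamma)$ are positive, then
\begin{equation}\label{eq:N3}
N_{X+Y,k+l}(\beta+\gamma)\ge\min\{1,\,N_{X,k}(\beta)+N_{Y,l}(\gamma)\}-\frac1p-\frac1D.
\end{equation}
Let $\Omega=[0,p)\times[0,D)$ and
$$
U=\{(\sigma,\theta)\in\Omega:\theta<d_X(\beta,kp+\lfloor\sigma\rfloor)\},
$$
and define $U'$ in the same way from $Y,\gamma,l$. These are down-sets, of areas $pDN_{X,k}(\beta)$ and $pDN_{Y,l}(\gamma)$. Their sum is a down-set, so its reduction modulo $p\Z\times D\Z$ is $(U+U')\cap\Omega$. By (C), this set has area at least $pD$ times the minimum in \eqref{eq:N3}.

On the other hand, put $d(j)=d_{X+Y}(\beta+\gamma,(k+l)p+j)$ for $0\le j<p$. Suppose that $(\sigma,\theta)\in\Omega$ is the sum of $(\sigma_1,\theta_1)\in U$ and $(\sigma_2,\theta_2)\in U'$, and that $\sigma\ge1$. With $j=\lfloor\sigma_1\rfloor+\lfloor\sigma_2\rfloor\ge\lfloor\sigma\rfloor-1$, Proposition~\ref{prop:d}(b) gives
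$$
\theta<d(j)+1\le d(\lfloor\sigma\rfloor-1)+1.
$$
So the area of $(U+U')\cap\Omega$ is at most $D+p+\sum_jd(j)$. This proves \eqref{eq:N3}.

Consider the functions $x'\mapsto N_{X,k}(\lfloor px'\rfloor)$ on $\R^{n-1}_+$, the integer part being taken in each coordinate. By Proposition~\ref{prop:d}(e), for fixed $X$ they vanish outside a bounded set and for all large $k$, uniformly in $p$. By \eqref{eq:N1} and \eqref{eq:N2}, their values at two points $x',y'$ of the same cube $z+[0,1)^{n-1}$, $z\in\Z_+^{n-1}$, differ by at most $\|x'-y'\|+n/p$. There are only countably many lattice sets. So the Arzel\`a-Ascoli argument provides a sequence of primes along which, for every $X$ and $k$, these functions converge uniformly to a function $f_{X,k}$ that is continuous on each such cube. Define
$$
X_k=\{(x',s): x'\in\R_+^{n-1},\ 0\le s<f_{X,k}(x')\}.
$$
This set is bounded and $\sigma$-compact. By \eqref{eq:N1}, $f_{X,k}(x'+y)\ge f_{X,k}(x')-\|y\|$ for $y\ge0$, so $X_k$ is shifted.

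By Proposition~\ref{prop:d}(a),
$$
\sum_k\mu(X_k)=\lim_p\frac{n!\,\#(p^2X\cap\Z^n)}{p^nD}=\frac{|X|}{|P|},
$$
which is (i). Each coordinate of $\lfloor p(x'+y')\rfloor-\lfloor px'\rfloor-\lfloor py'\rfloor$ is $0$ or $1$. Hence \eqref{eq:N3} and \eqref{eq:N1} yield
$$
f_{X+Y,k+l}(x'+y')\ge\min\{1,\,f_{X,k}(x')+f_{Y,l}(y')\}
$$
whenever $f_{X,k}(x')$ and $f_{Y,l}(y')$ are positive, and (ii) follows. Part (iii) is the limit of Proposition~\ref{prop:d}(c). Finally, Proposition~\ref{prop:d}(e) with $M=1$ gives $f_{A,0}(x')\le(1-\|x'\|)_+$ and $f_{A,k}=0$ for $k\ge1$. Together with \eqref{eq:N2} this gives (iv).
\end{proof}

\begin{remark}
Several ingredients of the construction are borrowed. Measuring spaces of functions by their leading terms is the method of Newton-Okounkov bodies \cite{Ok,KK}. Proposition~\ref{prop:d}(d) is a version of the theorem of Galligo, Bayer-Stillman and Pardue on generic initial ideals (see \cite[\S15.9]{Ei}), which also underlies Kalai's algebraic shifting \cite{Ka}. Lemma~\ref{lem:field} and (B) play the role of the uniform position principle in Castelnuovo's theory \cite{Ha}, and Lemma~\ref{lem:top} is a continuous analogue of Green's restriction theorem \cite{Gr}. The layers $X_k$ imitate the reduction modulo the diameter used on the line in \cite{LS,Ru}. A function field analogue of Freiman's theorem is studied in \cite{BCZ}.
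\end{remark}

\section{Best Constants in Stability Theorems of Freiman Type}

The inequalities below are invariant under translations and under a common dilation. A compact set is the decreasing limit of the unions of the closed dyadic cubes which meet it, and sums and convex hulls converge in the same way. So it suffices to prove the inequalities for lattice sets, with $A\supseteq[0,1]^n$. Once known for compact sets, they pass to bounded $\sigma$-compact sets by taking increasing unions.

Write $A^{(k)}=A+\dots+A$ for the sum of $k$ copies of $A$.

\begin{theorem}\label{th:sums}
Let $A,B\subseteq\R^n$ be compact sets of positive measure. Put $a=|A|^{1/n}$, $b=|B|^{1/n}$ and $\bar a=|\Co(A)|^{1/n}$. Then
\begin{equation}\label{eq:two}
|A+B|\ge(a+b)^n+\min\{a,b\}^n-(a+b-\bar a)_+^n,
\end{equation}
and for every $k\ge2$,
\begin{equation}\label{eq:many}
|A^{(k)}|\ge|A^{(k-1)}|+(ka)^n-(ka-\bar a)_+^n.
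\end{equation}
\end{theorem}

\begin{proof}
We apply Theorem~\ref{th:model}. Put $\alpha=a/\bar a\le1$ and $\beta=b/\bar a$, so that $\mu(A_0)=\alpha^n$ and $\sum_j\mu(B_j)=\beta^n$. Let
$$
H(s)=s^n-(s-1)_+^n,\qquad\varphi(v)=H(\alpha+v^{1/n}).
$$
The function $H$ is increasing, and Lemma~\ref{lem:top} says that $\mu(S\cap\{x_n<1\})\ge H(\mu(S)^{1/n})$. If $\mu(B_j)>0$, then Theorem~\ref{th:model}(ii) and the Brunn-Minkowski inequality, applied to $S=A_0+B_j$, give
$$
\mu((A+B)_j)\ge\varphi(\mu(B_j)).
$$

Suppose that only one set $B_j$ has positive measure. Since $(A+B)_{j+1}\supseteq B_j$, we obtain $|A+B|/|P|\ge\varphi(\beta^n)+\beta^n$.

Suppose instead that at least two of them have positive measure. The function $\varphi$ is concave, because
$$
\varphi'(w^n)=\Big(1+\frac\alpha w\Big)^{n-1}-\Big(1-\frac{1-\alpha}w\Big)_+^{n-1}
$$
decreases with $w$. Hence $\varphi-\varphi(0)$ is subadditive, and $\varphi(0)=\alpha^n$. It follows that $|A+B|/|P|\ge\varphi(\beta^n)+\alpha^n$. In both cases, multiplying by $|P|=\bar a^n$ gives \eqref{eq:two}.

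For \eqref{eq:many}, let $S$ be the sum of $k$ copies of $A_0$. Repeated use of Theorem~\ref{th:model}(ii) shows that $(A^{(k)})_0\supseteq S\cap\{x_n<1\}$, so $\mu((A^{(k)})_0)\ge H(k\alpha)$. By (iii), $(A^{(k)})_{j+1}\supseteq(A^{(k-1)})_j$ for all $j\ge0$. Now add the measures and use (i).
\end{proof}

The proof just given uses only the vertex $e_n$. To reach the best constants we must use the other vertices as well. We do this by applying the desired inequality to the lower half of $A_0$, and for that we need an elementary estimate.

\begin{lemma}\label{lem:calc}
Let $n\ge3$, $0\le\rho\le1/2$ and $T=\frac12(1+\rho+\dots+\rho^{n-1})$. Suppose that $m=m_1+m_2\le1$, where
\begin{equation}\label{eq:m}
m_1\ge(\rho+\tfrac12)^n-\rho^n,\qquad0\le m_2\le\rho^n,\qquad2^nm_2\le m^2.
\end{equation}
Then
$$
m-2^nm_2+\min\{m_1,\,T-m_1\}\ge\min\{m,\,1-m\}.
$$
\end{lemma}

\begin{proof}
Since $m-\min\{m,1-m\}=(2m-1)_+$, we must show that both $m_1+(2m-1)_+$ and $T-m_1+(2m-1)_+$ are at least $2^nm_2$. The first is immediate from
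$$
m+(2m-1)_+\ge2m^2\ge(2^n+1)m_2.
$$

For the second, put $x=2\rho$, $y=(1+x)/2$, $\theta=\rho^n-m_2\ge0$, and
$$
q(x)=T-\frac12+\rho^n=\sum_{k=1}^{n-1}\frac{x^k}{2^{k+1}}+\frac{x^n}{2^n}.
$$
Then $m\ge y^n-\theta$, so
$$
T-m_1+(2m-1)_+=T-\tfrac12+m_2+|m-\tfrac12|\ge q(x)+(y^n-\tfrac12)_+-2\theta.
$$
As $2^nm_2=x^n-2^n\theta$, it suffices to prove that
\begin{equation}\label{eq:q}
q(x)+(y^n-\tfrac12)_+\ge x^n\qquad(0\le x\le1).
\end{equation}

The coefficients of $2q$ form a probability distribution on the exponents, with mean $2-2^{1-n}$. By Jensen's inequality $2q(x)\ge x^2$. If $n\ge4$, put $z=x^{n/2}$. Then $2q(x)\ge z$ and $y^n\ge z$, so \eqref{eq:q} follows from $z/2+(z-\frac12)_+\ge z^2$, which holds on $[0,1]$.

If $n=3$, then \eqref{eq:q} reads $2x+x^2-7x^3+((1+x)^3-4)_+\ge0$. For $x\le3/5$ the left side is at least $x(2+x-7x^2)\ge0$. For $x\ge3/5$ it is at least $(1-x)(6x^2+2x-3)\ge0$.
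\end{proof}

\begin{theorem}\label{th:main}
Every compact set $A\subseteq\R^n$ of positive measure satisfies
$$
|A+A|\ge(2^n-1)|A|+\min\{|\Co(A)|,\,2|A|\}.
$$
Equality is attained for each value of $|\Co(A)|/|A|$ in $[2,\infty)$.
\end{theorem}

\begin{proof}
Let $c$ be the largest number in $[0,1]$ such that
\begin{equation}\label{eq:c}
|C+C|\ge2^n|C|+c\min\{|C|,\,|\Co(C)|-|C|\}
\end{equation}
for all compact $C\subseteq\R^n$. Then \eqref{eq:c} also holds for bounded $\sigma$-compact sets. We have to show that $c=1$.

Let $A\supseteq[0,1]^n$ be a lattice set, and apply Theorem~\ref{th:model}. Put
$$
S=A_0,\qquad Z=(A+A)_0,\qquad m=\mu(S)=|A|/|P|.
$$
Since $(A+A)_1\supseteq S$, we have
\begin{equation}\label{eq:gain}
\Gamma:=\frac{|A+A|}{|P|}-2^nm\ge m+\mu(Z)-2^nm.
\end{equation}
We shall prove that
\begin{equation}\label{eq:goal}
\Gamma\ge\frac{1+c}2\min\{m,\,1-m\}.
\end{equation}
By approximation this gives \eqref{eq:c} with $(1+c)/2$ in place of $c$, and hence $c=1$.

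Let $S(s)=\{x':(x',s)\in S\}$. Define $r(s)\ge0$ by requiring that $S(s)$ and $r(s)\Delta_{n-1}$ have the same measure, so that $m=n\int_0^1r(s)^{n-1}\,ds$. If $S(\frac12)$ is empty, then $S\subseteq\{x_n<\frac12\}$ and $Z\supseteq2S$. In that case $\Gamma\ge m$ and \eqref{eq:goal} holds.

Assume then that $S(\frac12)$ is nonempty. Put
$$
\rho=r(\tfrac12)\le\tfrac12,\qquad S'=S\cap\{x_n<\tfrac12\},\qquad m_1=\mu(S'),\qquad m_2=m-m_1.
$$
Since $S$ is shifted, $S(s')\supseteq S(s)+(s-s')\Delta_{n-1}$ for $s'\le s$. Thus $r(s')\ge r(s)+s-s'$ whenever $S(s)$ is nonempty. It follows that $r(s)\ge\rho+\frac12-s$ for $s\le\frac12$, and $r(s)\le(\rho+\frac12-s)_+$ for $s\ge\frac12$. Integration gives the first two conditions in \eqref{eq:m}. The third comes from Lemma~\ref{lem:top} applied to $2S$:
$$
2^nm_2\le(2m^{1/n}-1)_+^n\le m^2.
$$

\emph{Suppose that $n\ge3$.} Let $C=S'\cup\{e_0,\dots,e_{n-1}\}$. By Theorem~\ref{th:model}(ii) and (iii), all but finitely many points of $C+C$ lie in $Z$. The closure of $\Co(C)$ contains $\Delta_{n-1}\times\{0\}$ and $S(\frac12)\times\{\frac12\}$. The Brunn-Minkowski inequality in the horizontal sections therefore gives
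$$
\mu(\Co(C))\ge n\int_0^{1/2}(1-2s+2s\rho)^{n-1}\,ds=\frac{1-\rho^n}{2(1-\rho)}=T.
$$
By \eqref{eq:c}, $\mu(Z)\ge2^nm_1+c\min\{m_1,T-m_1\}$. So \eqref{eq:gain} and Lemma~\ref{lem:calc} yield
\begin{align*}
\Gamma&\ge(1-c)(m-2^nm_2)+c\big(m-2^nm_2+\min\{m_1,T-m_1\}\big)\\
&\ge(1-c)\,m(1-m)+c\min\{m,1-m\}.
\end{align*}
Since $m(1-m)\ge\frac12\min\{m,1-m\}$, this proves \eqref{eq:goal}.

\emph{Suppose that $n=2$.} As $S$ is a down-set, $S(s)$ is an interval with endpoints $0$ and $r(s)$ for $0\le s\le\frac12$. Since
$$
m_1=\int_0^{1/2}\big(r(s)+r(\tfrac12-s)\big)\,ds,
$$
there is $s\in[0,\frac12]$ with $r(s)+r(\frac12-s)\ge2m_1$. The set $S+S$ is a down-set, so $Z$ contains $[0,2m_1)\times[0,\frac12)$. It also contains $e_1+S'$, which lies in $\{x_1\ge1\}$. Hence
$$
\mu(Z\cap\{x_2<\tfrac12\})\ge\min\{1,2m_1\}+m_1.
$$
For $0\le s<\frac12$, the section of $Z$ at height $\frac12+s$ contains $S(\frac12)+S(s)$, an interval of length $\rho+r(s)$. Hence $\mu(Z\cap\{x_2\ge\frac12\})\ge\rho+m_1$. Substituting in \eqref{eq:gain}, we get
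$$
\Gamma-\min\{m,1-m\}\ge\rho-2m_2-\big(\min\{1,2m\}-\min\{1,2m_1\}\big).
$$
If $\rho\le\frac14$, the right side is at least $\rho-4m_2\ge\rho-4\rho^2\ge0$. If $\rho\ge\frac14$, then $m_1\ge\rho+\frac14\ge\frac12$, and the right side equals $\rho-2m_2\ge\rho-2\rho^2\ge0$. This completes the proof of \eqref{eq:goal}.

Finally, for $0<s\le1$ let
$$
Q_s=\Co\{e_0,\dots,e_{n-1},se_n\},\qquad A_s=Q_s\cup\{e_n\}.
$$
Then $\Co(A_s)=\Delta_n$ and $\mu(A_s)=s$. Apart from one point, $A_s+A_s$ is the union of $2Q_s$ and $e_n+Q_s$. These two simplices are disjoint if $s<\frac12$, and otherwise they meet in $e_n+(2-1/s)Q_s$. Therefore
\begin{equation}\label{eq:example}
\frac{|A_s+A_s|}{|A_s|}=2^n+1-\Big(2-\frac1s\Big)_+^n,
\end{equation}
and equality holds in the theorem when $s\le\frac12$.
\end{proof}

The stability theorems are now read off from Theorems~\ref{th:sums} and~\ref{th:main}.

\begin{corollary}
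Let $A,B\subseteq\R^n$ be compact sets of positive measure.

\noindent{\rm(i)} If $A$ is $\delta$-convex in measure with $\delta<2^{-n}$, then
$$
|\Co(A)\setminus A|\le2^n\delta\,|A|.
$$
The range of $\delta$ cannot be enlarged, and $2^n$ is the best constant valid throughout this range.

\noindent{\rm(ii)} If $|A|=|B|$, $0<t\le\frac12$, and $|tA+(1-t)B|=(1+\delta)|A|$ with $\delta<t^n$, then
$$
|\Co(B)\setminus B|\le\frac t{1-t}\cdot\frac\delta{t^n-\delta}\,|B|\qquad\text{and}\qquad|\Co(A)|<t^{-n}|A|.
$$

\noindent{\rm(iii)} If $|A^{(k)}|<(1^n+2^n+\dots+k^n)|A|$, then $|\Co(A)|<k^n|A|$.
\end{corollary}

\begin{proof}
In (i), Theorem~\ref{th:main} gives $\min\{|\Co(A)|,2|A|\}\le(1+2^n\delta)|A|<2|A|$, which is the stated estimate. By \eqref{eq:example}, the sets $A_s$ with $s\le\frac12$ are $2^{-n}$-convex in measure, and $|\Co(A_s)|/|A_s|=1/s$ is unbounded. For $s>\frac12$ the set $A_s$ is $\delta$-convex in measure for some $\delta<2^{-n}$, and $|\Co(A_s)\setminus A_s|/|A_s|\to1$ as $s\downarrow\frac12$. So the constant cannot be lowered.

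In (ii) we may assume that $|A|=|B|=1$. Put $\kappa=t/(1-t)\le1$ and $\zeta=(1-\delta/t^n)^{1/n}\in(0,1]$. Applying \eqref{eq:two} to the pair $(1-t)B$, $tA$ gives
$$
1-(1-t)|\Co(B)|^{1/n}\ge t\zeta,\qquad\text{that is,}\qquad|\Co(B)|^{1/n}\le1+\kappa(1-\zeta).
$$
By convexity and the inequality $(2-\zeta)\zeta\le1$,
$$
|\Co(B)|-1\le\kappa\big((2-\zeta)^n-1\big)\le\kappa(\zeta^{-n}-1)=\frac{\kappa\delta}{t^n-\delta}.
$$
Applying \eqref{eq:two} to the pair in the other order gives $t|\Co(A)|^{1/n}<1$.

For (iii), if $\bar a\ge ka$ then \eqref{eq:many} gives $|A^{(j)}|-|A^{(j-1)}|\ge j^n|A|$ for $2\le j\le k$. Summing over $j$ contradicts the hypothesis.
\end{proof}

\begin{remarks}
1. For $n=1$, Theorems~\ref{th:sums} and~\ref{th:main} become continuous forms of theorems of Freiman \cite{F}, Lev and Smeliansky \cite{LS}, and Lev \cite{L}; see also Ruzsa \cite{Ru}.

2. In $\R^n$, qualitative stability is due to Christ \cite{Ch}, and the first quantitative estimates to Figalli and Jerison \cite{FJ1,FJ2}. A bound $|\Co(A)\setminus A|\le C_n\delta|A|$ for sufficiently small $\delta$ was proved for $n\le3$ in \cite{FJ3}. Van Hintum, Spink and Tiba \cite{HST} proved it for all $n$ with $C_n=2(4n)^{5n}$, and gave an example showing that $C_n\ge2^n/n$.

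3. The thresholds in the Corollary were found by van Hintum and Keevash \cite{HK}, who proved that the convex hulls have bounded relative volume below them. A convex body together with a distant point shows that these thresholds cannot be raised.

4. For two sets and sufficiently small $\delta$, Figalli, van Hintum and Tiba \cite{FHT} bounded both $|\Co(A)\setminus A|$ and $|\Co(B)\setminus B|$ by $t^{-Cn^8}\delta|A|$. Part (ii) of the Corollary gives $|\Co(B)\setminus B|\le4t^{1-n}\delta|B|$ for all $\delta\le t^n/2$, and when $t=\frac12$ it applies to both sets. The power of $t$ is optimal: if $A=[0,1]^n$ and $B=A\cup\{(1+h)e_n\}$ with $h$ small, then $\delta=(1-t)t^{n-1}h$ and $|\Co(B)\setminus B|=h/n$. When $t<\frac12$ we do not obtain a linear bound for $A$. Nor do we treat the distance to a common convex set, which is estimated sharply in \cite{FHT}.

5. Theorem~\ref{th:main} is the best inequality of its linear form, but for $1<|\Co(A)|/|A|<2$ it does not give the exact minimum of $|A+A|/|A|$. We do not know whether the sets $A_s$ of \eqref{eq:example} are extremal in that range.

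6. There is a consequence for functions. Let $f$ be continuous on a convex body $U\subseteq\R^n$, let $g$ be its greatest convex minorant, and let $f^*(x)$ be the minimum of $\frac12(f(y)+f(z))$ over all $y,z\in U$ with midpoint $x$. Applying part (i) in $\R^{n+1}$ to $\{(x,s): f(x)\le s\le M\}$, with $M$ large, gives a Hyers-Ulam theorem in the mean:
$$
\int_U(f-g)\le2^{n+1}\int_U(f-f^*).
$$
The constant here cannot be less than $2^{n+1}/(n+1)$ \cite{HST2}. By contrast, the best constants for the uniform norm grow like $\log_2n$ \cite{DHR1,DHR}.
\end{remarks}

\end{document}
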